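\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\arccot}{arccot}

\title{A stochastic Airy operator for Dyson's Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Adler, Nordenstam and van Moerbeke found that the spectra of two consecutive minors of Dyson's matrix process form a diffusion, which makes sense for all $\beta>0$. This diffusion is equivalent to a process of tridiagonal matrices. We find its scaling limit at the edge of the spectrum, for every $\beta>0$. The limit is a stationary, reversible Markov process of stochastic Airy operators $-\partial_x^2+x+\frac2{\sqrt\beta}b_t'(x)$, whose eigenvalues form, up to sign, the Airy$_\beta$ line ensemble. We describe its transition probabilities, derive a closed stochastic equation for its Weyl function, and compute the quadratic variation of its potential. We also show that no Ornstein--Uhlenbeck evolution of the potential produces the Airy$_\beta$ line ensemble.
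\end{abstract}

\maketitle

\section{Introduction}

The eigenvalues of a matrix with Ornstein--Uhlenbeck entries perform the Brownian motion discovered by Dyson \cite{Dy}. Adler, Nordenstam and van Moerbeke \cite{ANvM} proved that one may add the spectrum of one minor, but not of two, without losing the Markov property. They also extended the resulting two-level diffusion to all $\beta>0$. Two interlacing spectra carry the same information as one Jacobi matrix. At a fixed time this is the tridiagonal model of Dumitriu and Edelman \cite{DE}, whose edge limit is the stochastic Airy operator \cite{ES,RRV}. Does the whole process have an operator limit, and if so, how does the white noise potential move? We show that the limit exists and identify it. It is a reversible Markov process on Wiener space. It is Gaussian at each time, but it is not a Gaussian process.

Holcomb and Paquette \cite{HP} derived equations for tridiagonal models of Dyson's motion at finite $n$. Edelman, Jeong and Nissim \cite{EJN} proved, for $\beta=1$, that any fixed number of rows of the tridiagonalized matrix process converge to independent Ornstein--Uhlenbeck processes. This led them to a Gaussian candidate for the limiting operator, against which they found numerical and perturbative evidence. The operator limit involves of the order of $n^{1/3}$ rows, and Gorin, Xu and Zhang \cite[Section 1]{GXZ} describe its computation as a hard open problem. Theorem \ref{Th:main} solves this problem, and Theorem \ref{Th:Gauss} rules out the Gaussian candidate.

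The edge limit of the eigenvalues alone is known. It was obtained by Landon \cite{La} for $\beta\ge1$, and in \cite{GXZ} and by Huang and Zhang \cite{HZ} for all $\beta>0$; see \cite{HXX} for its universality. We use this convergence. At a single time, the spectral weights of the stochastic Airy operator were studied in \cite{GH}, and the operator limit was recently extended to Wigner matrices in \cite{Kw}. Our proofs also use the eigenvector moment flow of Bourgade and Yau \cite{BY}, which for general $\beta$ is the duality of \cite{GKRV}, and the forward and backward martingales of Lyons and Zheng \cite{LZ}. The use of orthogonal polynomials to differentiate Jacobi entries follows \cite{HP}.

The paper is arranged as follows. Section \ref{sec:results} contains the statements. Section \ref{sec:id} collects identities for Jacobi matrices, and Section \ref{sec:est} the estimates needed at a fixed time. The transition probabilities of the limit are found in Section \ref{sec:trans}. Convergence of the potential and the stochastic equations are proved in Section \ref{sec:sde}. The last section deals with Gaussian potentials.

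\section{The two-level diffusion and the stochastic Airy operator}\label{sec:results}

Fix $\beta>0$ and set
$$\theta=\beta/2,\qquad h=n^{-1/3},\qquad v(x)=h^{-1}-hx/2,\qquad f_z(x)=(x-z)^{-1}.$$
We write $f[x,y]$ and $f[x,x,y]$ for divided differences. For a measure $\rho$, put $\rho(f)=\int f\,d\rho$ and
$$\langle f,g\rangle_\rho=\iint f[x,y]\,g[x,y]\,\rho(dx)\rho(dy),\qquad |f|_\rho^2=\langle f,\bar f\rangle_\rho .$$
The $L^p$ norm of a random variable is $\|\cdot\|_p$. Constants may depend on $\beta$, on $p$, and on a bounded range of the variables $(t,x)$ of the potential. Estimates are asserted for all large $n$, and the index $n$ is often dropped.

Let $(\lambda(\tau),\mu(\tau))$ be the two-level diffusion of \cite{ANvM} in equilibrium, so that $\lambda_1\le\dots\le\lambda_n$ has density proportional to $e^{-\theta\sum\lambda_i^2}\prod_{i<j}|\lambda_i-\lambda_j|^\beta$. With $P_n=\prod(z-\lambda_i)$ and $P_{n-1}=\prod(z-\mu_j)$, introduce the edge variables
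$$\La_i(t)=\sqrt2\,n^{1/6}\bigl(\sqrt{2n}-\lambda_{n+1-i}\bigr),\qquad w_i(t)=n\frac{P_{n-1}}{P_n'}(\lambda_{n+1-i}),\qquad \tau=ht/2 .$$
Then $w_i\ge0$, $\sum w_i=n$, and the equations of \cite{ANvM} become
\begin{align}
d\La_i&=\sqrt{\tfrac2\beta}\,dW_i+\Bigl(v(\La_i)+\sum_{j\ne i}\frac1{\La_i-\La_j}\Bigr)dt,\label{dL}\\
dw_i&=\sum_{j\ne i}\Bigl(\frac{w_j-w_i}{(\La_i-\La_j)^2}\,dt+\frac2{\sqrt\beta}\frac{\sqrt{w_iw_j}}{\La_i-\La_j}\,dW_{ij}\Bigr),\label{dw}
\end{align}
with independent Brownian motions $W_i$ and $W_{ij}=W_{ji}$. Indeed, for $\beta=1,2,4$ the $w_i/n$ are the squared moduli of the last coordinates of the eigenvectors, and \eqref{dw} is the usual perturbation formula. Both generators are affine in $1/\beta$, so they agree for every $\beta$.

For small $\beta$ particles collide, and the process is understood as follows. Equation \eqref{dL} has a unique strong solution in the closed Weyl chamber \cite{CL}, which is reversible. Given its stationary version, run the diffusion on the simplex with generator
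\begin{equation}\label{cap}
\sum_{i<j}\min\bigl(J,(\La_i-\La_j)^{-2}\bigr)\,\mathcal D_{ij},\qquad
\mathcal D_{ij}=\frac{w_iw_j}{\theta}(\partial_i-\partial_j)^2-(w_i-w_j)(\partial_i-\partial_j).
\end{equation}
Each $\mathcal D_{ij}$ is symmetric when $w/n$ has the Dirichlet$(\theta,\dots,\theta)$ law, which we take as the marginal. The limit $J\to\infty$ exists by Lemma \ref{L:coll}, and it defines a stationary reversible process $(\La,w)$. For $\beta\ge1$ the $\La_i$ never collide and the cutoff $J$ is not needed.

Put $\rho_n=\sum w_i\delta_{\La_i}$. Let $H_n(t)$ be the Jacobi matrix with spectral measure $\rho_n/n$ at $e_1$, written as
\begin{equation}\label{Hn}
(H_n)_{kk}=2h^{-2}+\alpha_k,\qquad (H_n)_{k,k+1}=-h^{-2}r_k,\qquad r_k>0 .
\end{equation}
For $\beta=1,2,4$ this is the rescaled Householder tridiagonalization of Dyson's matrix process. At a fixed time the entries are independent, with $\alpha_k\sim N(0,\frac2{\beta h})$ and $\beta nr_k^2\sim\chi^2_{\beta(n-k)}$ \cite{DE}. Thus $H_n$ is a discrete Schr\"odinger operator of mesh $h$, whose integrated potential is
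\begin{equation}\label{Yn}
Y_n(t,kh)=A_k+R_k,\qquad A_k=h\sum_{j\le k}\alpha_j,\qquad R_k=-h^{-1}\sum_{j\le k}\log r_j^2 .
\end{equation}
We interpolate linearly in $x=kh$. We shall see that, for $x$ bounded and $n$ large, $Y_n$ is defined and continuous at all times.

For continuous $Y$ with $Y(0)=0$, the equation $-u''+Y'u=zu$ means
\begin{equation}\label{ode}
u'(x)=u'(0)+u(0)Y_z(x)+\int_0^x\bigl(Y_z(x)-Y_z(y)\bigr)u'(y)\,dy,\qquad Y_z(x)=Y(x)-zx .
\end{equation}
Let $\varphi_x(z)$ and $\vartheta_x(z)$ be the solutions with $(u(0),u'(0))=(0,1)$ and $(1,0)$. In the limit point case, the Weyl function $m(z)$ is defined by $\vartheta+m\varphi\in L^2(\R_+)$, and the spectral measure $\rho$ is the measure in its Herglotz representation. The \emph{stochastic Airy operator} $\HH(b)$ is the Dirichlet operator with
$$Y(x)=\frac{x^2}2+\frac2{\sqrt\beta}\,b(x),\qquad b\text{ a standard Brownian motion}.$$
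We use the following known results.
\begin{enumerate}
\item[(F1)] Almost surely $\HH(b)$ is in the limit point case and has eigenvalues $\La_1<\La_2<\dots\to\infty$. Their law is the limit of the equilibrium law of \eqref{dL}. The quadratic form of $\HH(b)$ dominates $c\int u'^2-C\int u^2$ with random $c,C>0$ \cite{RRV,Mi}. If $\psi_i$ are the normalized eigenfunctions, then $\rho=\sum\psi_i'(0)^2\delta_{\La_i}$.
\item[(F2)] The measure $\rho$ determines $Y$. This is \cite[Theorem 3.4]{EGNT} with $p=r=1$, $s=-Y$, $q=-Y^2$. Its bounded type hypothesis holds because the endpoint $0$ is regular.
\item[(F3)] The stationary solution of \eqref{dL} converges in law, locally uniformly in $t$ and jointly for finitely many $i$, to $-\mathcal A_i^\beta(t)$, where $\mathcal A^\beta$ is the Airy$_\beta$ line ensemble \cite{GXZ}. (The theorem there concerns the motion without confinement started from $0$, which becomes \eqref{dL} under the usual exponential change of time.)
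\item[(F4)] Let $N(x)=\#\{i:\La_i\le x\}$ in equilibrium, and let $\bar N$ be the distribution function of the density $\frac1\pi\sqrt{x(1-h^2x/4)}$ on $\Sigma=[0,4h^{-2}]$. Then $\|\int f_z\,d(N-\bar N)\|_p\le C/\Im z$ for $\Re z\in\Sigma$ and $0<\Im z\le ch^{-2}$ \cite[Theorem 1.1 and Remark 1.3]{BMP}.
\end{enumerate}

To describe the transition probabilities, consider finite configurations $\eta=(\eta_1,\eta_2,\dots)$ of particles on the positive integers. Put $D(\eta,w)=\prod_i(\theta w_i)^{\eta_i}/(\theta)_{\eta_i}$, where $(\theta)_k$ is the rising factorial. Given a path $\La$, let a particle move from $i$ to $j$ at the rate
\begin{equation}\label{rates}
\frac{\eta_i(1+\eta_j/\theta)}{(\La_i(u)-\La_j(u))^2}.
\end{equation}
Let $U_{s,t}(\eta,\eta')$ be the probability of going from $\eta$ to $\eta'$ while $u$ decreases from $t$ to $s$. In Section \ref{sec:trans} we construct this stochastic matrix as a limit of truncations, for infinitely many sites and in the presence of collisions.

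\begin{theorem}\label{Th:main}
Let $\beta>0$. As $n\to\infty$, the potential and the eigenvalues of $H_n(t)$ converge jointly in law, locally uniformly in $(t,x)\in\R\times\R_+$:
$$Y_n(t,x)\longrightarrow\frac{x^2}2+\frac2{\sqrt\beta}\,b_t(x),\qquad \La_i^n(t)\longrightarrow\La_i(t).$$
The limit has the following properties.
\begin{enumerate}
\item[(i)] Each $b_t$ is a standard Brownian motion, and $t\mapsto b_t$ is a stationary, reversible Markov process on $C(\R_+)$. The field $b_t(x)$ is locally H\"older of every order less than $1/2$.
\item[(ii)] The process $-\La$ is the Airy$_\beta$ line ensemble. For each $t$, almost surely, $\La_1(t)<\La_2(t)<\cdots$ are the eigenvalues of $\HH(b_t)$.
\item[(iii)] The path $b_t$ is a measurable function of its spectral measure $\rho_t=\sum w_i(t)\delta_{\La_i(t)}$. Given the whole of $\La$, the $w_i(t)$ at a fixed time are independent Gamma variables of shape $\theta$ and mean $1$, and for $s<t$,
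\begin{equation}\label{dual}
\E\bigl[D(\eta,w(t))\bigm|\La,\ w(u),\,u\le s\bigr]=\sum_{\eta'}U_{s,t}(\eta,\eta')\,D(\eta',w(s)).
\end{equation}
\end{enumerate}
\end{theorem}

Parts (ii) and (iii) determine the law of $b$. The next theorem gives its infinitesimal description. Let $m_t$ be the Weyl function of $\HH(b_t)$, let $N_t$ be the counting function of its poles, and put
\begin{equation}\label{S}
S_t(z)=-\sqrt{-z}+\int_\R\frac{N_t(x)-\frac2{3\pi}x_+^{3/2}}{(x-z)^2}\,dx .
\end{equation}

\begin{theorem}\label{Th:sde}
{\rm(i)} For nonreal $z,\zeta$, with primes denoting $z$-derivatives,
\begin{equation}\label{weyl}
\begin{gathered}
dm_t(z)=\Bigl(S_t(z)\,m_t'(z)+\Bigl(\frac1\beta-\frac12\Bigr)m_t''(z)+\frac12\Bigr)dt+dM_t(z),\\
d\langle M(z),M(\zeta)\rangle_t=\frac2\beta\Bigl(\frac{m_t(z)-m_t(\zeta)}{z-\zeta}\Bigr)^2dt ,
\end{gathered}
\end{equation}
where the $M(z)$ are continuous martingales in the filtration of $b$.

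{\rm(ii)} Let $x,y\ge0$. Along deterministic partitions $(t_j)$ of $[0,T]$ with mesh tending to $0$,
\begin{equation}\label{qv}
\sum_j\bigl(b_{t_{j+1}}(x)-b_{t_j}(x)\bigr)\bigl(b_{t_{j+1}}(y)-b_{t_j}(y)\bigr)\longrightarrow2\int_0^T\bigl\langle\varphi_x^2,\varphi_y^2\bigr\rangle_{\rho_t}\,dt
\end{equation}
in $L^1$, where $\varphi$ is computed from $b_t$.
\end{theorem}

Equation \eqref{weyl} is a two-level counterpart of the equation for $S_t$ studied in \cite{HZ}. Since the limit is a process of operators, it also governs every critical rank one perturbation. At a single time the following statement is due to Bloemendal and Vir\'ag \cite{BV}.

\begin{corollary}\label{Cor}
Jointly for finitely many $i$, $t$ and $\xi\in\R$, the $i$th eigenvalue of $H_n(t)-h^{-2}(1+h\xi)^{-1}e_1e_1^\top$ converges in law to the $i$th eigenvalue of $-\partial_x^2+x+\frac2{\sqrt\beta}b_t'$ with the boundary condition $u'(0)=\xi u(0)$.
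\end{corollary}

The most familiar reversible dynamics on Wiener space are the Ornstein--Uhlenbeck processes. These are the centered Gaussian processes $\tilde b_t$ with
\begin{equation}\label{OU}
\E\Bigl[\int f\,d\tilde b_s\int g\,d\tilde b_t\Bigr]=\bigl(f,e^{-|t-s|Q}g\bigr)_{L^2(\R_+)},
\end{equation}
where $Q\ge0$ is self-adjoint and possibly unbounded. In our units, the candidate of \cite{EJN} has $Q$ equal to multiplication by $x$.

\begin{theorem}\label{Th:Gauss}
For no $\beta>0$ and no $Q$ do the two lowest eigenvalues of $\HH(\tilde b_t)$ have the finite-dimensional distributions of $(-\mathcal A_1^\beta,-\mathcal A_2^\beta)$. In particular, the field $b_t(x)$ of Theorem \ref{Th:main} is not Gaussian.
\end{theorem}

\begin{remark}
For $Y=0$ one has $\varphi_x^2[\lambda,\mu]=-\frac12\iint_{u,u'\ge0,\,u+u'\le2x}\varphi_u(\lambda)\varphi_{u'}(\mu)\,du\,du'$. Parseval's identity then gives $2\langle\varphi_x^2,\varphi_y^2\rangle_\rho=\min(x,y)^2$, which is the covariation rate of \eqref{OU} with $Q=x$. So the Gaussian candidate is what \eqref{qv} gives when the potential is neglected on the right-hand side.
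\end{remark}

\section{Some identities for Jacobi matrices}\label{sec:id}

Let $H_n$ be any matrix of the form \eqref{Hn}, and set $r_0=1$. Its eigenvalue equation is
\begin{equation}\label{rec}
r_kq_{k+1}+r_{k-1}q_{k-1}=\bigl(2+h^2(\alpha_k-z)\bigr)q_k .
\end{equation}
Let $q_k(z)$ be the solution with $q_0=0$ and $q_1=h$. The polynomials $q_k/h$ are orthonormal for $\rho_n/n$.

The sums $A_k$ and $R_k$ are smooth functions of the first $2k$ moments of $\rho_n$, as long as $\rho_n$ has more than $k$ atoms. Under a variation $\delta\rho_n$ of total mass zero,
\begin{equation}\label{var}
\delta A_k=-r_k\,\delta\rho_n(q_kq_{k+1}),\qquad \delta R_k=-\delta\rho_n(q_{k+1}^2).
\end{equation}
To see this, let $\pi_k=z^k-(\sum_{j\le k}(H_n)_{jj})z^{k-1}+\cdots$ be the monic orthogonal polynomials. Varying $\rho_n(\pi_k\pi_{k-1})=0$ gives the first formula. Varying $\rho_n(\pi_k^2)=nh^{-4k}e^{-hR_k}$, and using $\delta\pi_k\perp\pi_k$, gives the second.

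For any solution of \eqref{rec}, the numbers $u_k=r_0\cdots r_{k-1}q_k$ satisfy
\begin{equation}\label{rec2}
u_{k+1}-2u_k+u_{k-1}=h^2\bigl((\alpha_k-z)u_k+\gamma_ku_{k-1}\bigr),\qquad \gamma_k=h^{-2}(1-r_{k-1}^2).
\end{equation}

\begin{lemma}\label{L:det}
Suppose that $A_{\lfloor x/h\rfloor}$ and $R_{\lfloor x/h\rfloor}$ converge locally uniformly to continuous functions with sum $Y$. Put $k=\lfloor x/h\rfloor$ and $g_n=-q_{k+1}(q_{k+1}+r_kq_k)$. Then, locally uniformly in $z\in\mathbb C$,
$$g_n(z)\to-2\varphi_x(z)^2,\qquad g_n(4h^{-2}-z)\to0 .$$
If $Y$ is in the limit point case, then $m_n(z):=\rho_n(f_z)-h^{-1}\to m(z)$ locally uniformly off the real axis, and $\rho_n\to\rho$ vaguely.
\end{lemma}

\begin{proof}
Let $\tilde R_k=h\sum_{j\le k}\gamma_j$. Since $r_j^2=e^{-h(R_j-R_{j-1})}$, we have $r_0\cdots r_{k-1}\to1$ and $|\tilde R_k-R_{k-1}|\le Ckh\max_{j\le k}(R_j-R_{j-1})^2\to0$. With $u_k'=(u_{k+1}-u_k)/h$, summation of \eqref{rec2} yields
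$$u_k'=u_0'+u_0(A_k+\tilde R_k-zkh)+h\sum_{l<k}\bigl(A_k-A_l+\tilde R_k-\tilde R_{l+1}-z(k-l)h\bigr)u_l' .$$
The coefficients converge uniformly to those of \eqref{ode}. By Gronwall's inequality, solutions with given $(u_0,u_0')$ converge locally uniformly in $(x,z)$. This proves the first limit.

Replacing $(\alpha,z)$ by $(-\alpha,4h^{-2}-z)$ multiplies $q_k$ by $(-1)^{k-1}$. So $g_n(4h^{-2}-z)$ equals $-q_{k+1}(q_{k+1}-r_kq_k)(z)$ computed with $-\alpha$, and this tends to $0$.

The vector $\psi=h^{-2}(H_n-z)^{-1}e_1$, extended by $\psi_0=1$, solves \eqref{rec}. Moreover $(\psi_1-\psi_0)/h=m_n$ and $h\sum_{k\ge1}|\psi_k|^2=\Im m_n/\Im z$. The sum over $kh\le1$ is quadratic in $m_n$, with convergent coefficients and a positive limiting leading coefficient. Hence $m_n$ is bounded. For any limit point $m_*$, the same identity shows that $\vartheta+m_*\varphi\in L^2$, so $m_*=m$. Pointwise convergence of Herglotz functions is locally uniform and implies vague convergence of their measures.
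\end{proof}

Finally, for smooth $f$ define
$$\GG f(x)=v(x)f'(x)+\Bigl(\frac1\beta-\frac12\Bigr)f''(x)+\sum_{j=1}^nf[x,x,\La_j].$$
Separating the term $j=i$ gives
\begin{equation}\label{G1}
\GG f(\La_i)=\Bigl(\frac{f''}\beta+vf'\Bigr)(\La_i)+\sum_{j\ne i}\Bigl(\frac{f'(\La_i)}{\La_i-\La_j}+\frac{f(\La_j)-f(\La_i)}{(\La_i-\La_j)^2}\Bigr).
\end{equation}
Since $f_z[x,x,y]=f_z(x)^2f_z(y)$, we also have
\begin{equation}\label{G2}
\GG f_z=S_n(z)f_z^2+\frac h2f_z+\Bigl(\frac2\beta-1\Bigr)f_z^3,\qquad S_n(z):=\sum_{j=1}^nf_z(\La_j)-v(z).
\end{equation}

\section{Estimates at a fixed time}\label{sec:est}

Let $d(z)=\min(|z|,|z-4h^{-2}|)$ and $\kappa_z=(1+d(z))^{1/2}$. Let $e(x)$ be the distance from $x$ to $\Sigma$.

The law of the ordered vector $\La$ is log-concave, so the law of each $\La_i$ is log-concave. For fixed $i$ these laws are tight by (F1). By Borell's lemma they have exponential tails, uniformly in $n$.

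\begin{lemma}\label{L:count}
For all real $x$, $\ \|N(x)-\bar N(x)\|_p\le C\log(2+d(x))\,e^{-c\,e(x)}$.
\end{lemma}

\begin{proof}
By symmetry we may take $x\le2h^{-2}$. For $x\le0$, use
$$N(x)\le1_{\{\La_1\le x\}}(1+\La_1^2)\,\Im\int f_{\ii}\,dN,$$
together with (F4) and the tail of $\La_1$.

For $x\ge0$ we use Pleijel's argument. Put $\zeta=x+\ii/\kappa_x$. Integrate the elementary bound
$$\Bigl|\pi1_{\{u\le0\}}-\arccot u+\frac u{1+u^2}\Bigr|\le\frac C{1+u^2},\qquad u=\frac{y-x}{\Im\zeta},$$
against $dN(y)$ and $d\bar N(y)$. By (F4) and the bound $\Im\int f_\zeta\,d\bar N\le C\kappa_x$, the quantity $\pi(N-\bar N)(x)$ differs from $-\Im\int\log(y-\zeta)\,d(N-\bar N)(y)$ by $O(1)$ in $L^p$. Subtract the same relation at $x=0$. It remains to bound $\int_{\ii}^\zeta\int f_z\,d(N-\bar N)\,dz$. Take a path consisting of two vertical segments and a horizontal one at height $\min(1+x,ch^{-2})$. Then (F4) gives $C\log(2+x)$.
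\end{proof}

We record three consequences. First,
\begin{equation}\label{Sn}
S_n(z)=-\sqrt{-z(1-h^2z/4)}+\int\frac{N(x)-\bar N(x)}{(x-z)^2}\,dx .
\end{equation}
So $S_n(z)$ is bounded in every $L^p$, and it converges to \eqref{S} jointly with the eigenvalues. Second, $w$ is independent of $\La$ and $\|w_i\|_p\le C$. Minkowski's inequality, conditionally on $\La$, gives
\begin{equation}\label{mass}
\|\rho_n(I_a)\|_p\le C\kappa_ae^{-c\,e(a)},\qquad I_a=[a,a+1),\quad a\in\mathbb Z .
\end{equation}
Third, let $\bar N(\bar\La_j)=j$ and $\hat\jmath=\min(j,n-j)\ge1$. The density of $\bar N$ near $\bar\La_j$ has order $\hat\jmath^{1/3}$, so the case $p=4$ gives the summable bound
\begin{equation}\label{rig}
\Prob(|\La_j-\bar\La_j|>\ep)\le C_\ep\,\hat\jmath^{-4/3}\log^4(2+\hat\jmath).
\end{equation}

The next estimate controls the speed of $n^{1/3}$ rows of $H_n$ at once.

\begin{proposition}\label{P:energy}
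Fix $L$. Let $kh\le L$, and let $g$ be $q_{k+1}^2$ or $r_kq_kq_{k+1}$. Then $\rho_n(g^2)$ and $|g|_{\rho_n}^2$ are bounded in every $L^p$, uniformly in $k$ and $n$. For $E\ge1$, the part of the double integral $|g|^2_{\rho_n}$ at distance more than $E$ from both $(0,0)$ and $(4h^{-2},4h^{-2})$ is $O(E^{-1/2})$ in $L^p$.
\end{proposition}

\begin{proof}
Write $2-h^2z=2\cos\omega$, $\nu(z)=|\Im\omega|/h$ and $s_k=h\sin(k\omega)/\sin\omega$. We have $|\sin\omega|^2=\frac{h^4}4|z||z-4h^{-2}|\ge h^2d(z)/2$. Therefore
$$|s_k|\le C\kappa_z^{-1}e^{\nu kh}\quad(kh\le L+1),\qquad |\nabla\nu|\le(2d)^{-1/2},\qquad \nu=0\text{ on }\Sigma .$$
Variation of constants in \eqref{rec2} gives
$$u_k=s_k+h\sum_{j<k}s_{k-j}(\alpha_ju_j+\gamma_ju_{j-1}).$$
The pairs $(\alpha_j,\gamma_j)$ are independent, and $u_j$ depends only on the earlier ones. They have means $O(1)$ and $L^p$ norms $O(h^{-1/2})$. For $p\ge2$ and $y_k=e^{-\nu kh}\|u_k\|_p$, Burkholder's inequality yields $y_k^2\le C\kappa_z^{-2}+Ch\sum_{j<k}y_j^2$. Hence $y_k\le C/\kappa_z$. The moments of the $\chi$ distribution show that $r_k$ and $(r_1\cdots r_k)^{-1}$ are bounded in every $L^p$, so the same bound holds for $q_k$.

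On the disc $|z-a|\le5\kappa_a$ we have $\kappa_z\asymp\kappa_a$ and $\nu\le C+\sqrt{2e(a)}$. By Cauchy's formula, $\hat g_a=\sup_{|z-a|\le4\kappa_a}|g(z)|$ satisfies
$$\|\hat g_a\|_p\le C\kappa_a^{-2}e^{C\sqrt{e(a)}} .$$
With \eqref{mass} this gives $\|\rho_n(g^2)\|_p\le C\sum_a\kappa_a^{-3}\le C$.

Now let $\kappa_a\le\kappa_{a'}$. On $I_a\times I_{a'}$ we have
$$|g[x,y]|\le\frac{C(\hat g_a+\hat g_{a'})}{\kappa_a+|a-a'|}.$$
This follows from Cauchy's estimate for $g'$ if $|a-a'|\le2\kappa_a$, and from the definition otherwise. Use \eqref{mass}, H\"older's inequality and $\kappa_{a'}\le\kappa_a+|a-a'|^{1/2}$. The contribution of $I_a\times I_{a'}$ to $|g|_{\rho_n}^2$ then has $L^p$ norm at most
$$C\kappa_a^{-3}\,\frac{\kappa_a+|a-a'|^{1/2}}{(\kappa_a+|a-a'|)^2}.$$
The sum of the last fraction over $a'$ is bounded, so the total sum is bounded. The terms with $d(a)>E/4$ or $|a-a'|>E/4$ add up to $O(E^{-1/2})$.
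\end{proof}

\section{Transition probabilities}\label{sec:trans}

Let $\mathcal L_{ij}$ be the generator which moves a particle from $i$ to $j$ at rate $\eta_i(1+\eta_j/\theta)$, and from $j$ to $i$ at rate $\eta_j(1+\eta_i/\theta)$. Differentiation of a monomial shows that $\mathcal D_{ij}D=\mathcal L_{ij}D$, where the two operators act on $w$ and on $\eta$ respectively.

Let $U^{K,J}_{s,t}[\La]$ be the transition matrix for the rates \eqref{rates}, with the cutoff of \eqref{cap} and with jumps only between sites $i,j\le K$. The process \eqref{cap} then satisfies \eqref{dual} with $U^{n,J}$. We remove first $J$ and then $K$.

Writing \eqref{dL} for the reversed process and subtracting, we find
\begin{equation}\label{LZ0}
\La_i(t)-\La_i(s)=(2\beta)^{-1/2}\bigl(W_i(t)-W_i(s)+\hat W_i(t)-\hat W_i(s)\bigr),
\end{equation}
where $\hat W_i$ is another Brownian motion. This representation passes to the limit in (F3). By L\'evy's modulus of continuity, each path satisfies, on bounded intervals,
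\begin{equation}\label{levy}
|\La_i(u)-\La_i(u')|^2\le C|u-u'|\log\frac1{|u-u'|},\qquad |u-u'|\le\tfrac12,
\end{equation}
with a random constant. Call $(\La_1,\dots,\La_K)$ \emph{good} if \eqref{levy} holds and its collision times form a Lebesgue null set. By Fubini's theorem and (F1), the paths are almost surely good, both for finite $n$ and in the limit.

\begin{lemma}\label{L:coll}
Let $\La$ be good on $[s,t]$. If continuous paths $\La^l$ converge uniformly to $\La$ and $J_l\to\infty$, then $U_{s,t}^{K,J_l}[\La^l]$ converges to a limit $U^K_{s,t}[\La]$ which depends only on $\La$. In particular $U^K_{s,t}$ is continuous on the set of good paths.
\end{lemma}

\begin{proof}
Fix the number of particles. Each $\mathcal L_{ij}$ is symmetric and nonpositive for the weight $\prod(\theta)_{\eta_i}/\eta_i!$. So all transition matrices are contractions of one finite-dimensional Hilbert space. Near a time without collisions the rates converge uniformly, and so do the transition matrices.

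Let $u$ be a collision time, let $Z$ be the set of pairs which collide at $u$, and let $\Pi_u$ be the orthogonal projection onto $\bigcap_Z\ker\mathcal L_{ij}$. In a neighbourhood of $u$ the other rates are bounded for large $l$. On an interval $I\ni u$ in this neighbourhood, omitting them changes the transition matrix by at most $C(u)|I|$, where we take $C(u)$ to be a positive integer. The matrix that remains is the identity on the range of $\Pi_u$. On the orthogonal complement its norm is at most
$$\exp\Bigl(-c\int_I\min_{\{i,j\}\in Z}\min\bigl(J_l,(\La_i^l-\La_j^l)^{-2}\bigr)\,du'\Bigr).$$
This tends to $0$ by Fatou's lemma and \eqref{levy}, because $\int_0dy/(y\log\frac1y)=\infty$. Thus the transition matrix over $I$ is within $C(u)|I|+o(1)$ of $\Pi_u$.

For each integer $k\ge1$, cover the null set of collision times with $C(u)=k$ by an open set of measure at most $\ep2^{-k}/k$. Shrink their neighbourhoods so that they lie in this set. By Cousin's lemma, $[s,t]$ has a finite partition into intervals, each of which contains a point $u$ and lies in the neighbourhood of $u$. The errors $C(u)|I|$ add up to at most $\ep$, so our sequence is Cauchy. Interlacing two sequences shows that the limit depends only on $\La$, and a diagonal argument gives the continuity.
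\end{proof}

With $K=n$, the lemma shows that the joint moments of the weights \eqref{cap} given $\La$ converge as $J\to\infty$. This completes the definition of the process for finite $n$. Next we show that the particles do not escape to infinity.

\begin{lemma}\label{L:esc}
For fixed $\eta$ and $s<t$,
$$\lim_{K\to\infty}\limsup_{n\to\infty}\E\sum_{\eta'}\bigl|U^n_{s,t}[\La^n](\eta,\eta')-U^K_{s,t}[\La^n](\eta,\eta')\bigr|=0 .$$
\end{lemma}

\begin{proof}
By reversibility we may run the chains forward on $[0,T]$, $T=t-s$. Restore the cutoff $J$. The chains on $n$ and on $K$ sites can be coupled until the first time $\sigma$ at which a particle leaves $\{1,\dots,K\}$. It suffices to bound $\Prob(\sigma\le T)$.

For $y\ge1$ put $f(x)=x^2/(x^2+y^2)=1-y\Im f_{\ii y}(x)$ and $X=\sum\eta_if(\La_i)$. The terms $\eta_i\eta_j/\theta$ in the rates cancel in the drift of $X$. By \eqref{G1} this drift is $\sum\eta_i\GG f(\La_i)$, up to an error bounded by a multiple of
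\begin{equation}\label{err}
\sum_{i\ne j}\frac{|f[\La_i,\La_j]|}{|\La_i-\La_j|}\,1_{\{|\La_i-\La_j|^{-2}>J\}} .
\end{equation}
Since $\beta>0$, the inverse gaps are integrable, and \eqref{err} tends to $0$ in $L^1$ as $J\to\infty$. By \eqref{G2}, $\sup|\GG f|\le|S_n(\ii y)|/y+h+Cy^{-2}$. By (F4) and \eqref{Sn}, $\E|S_n(\ii y)|\le C\sqrt y$ for large $n$. If $\La_{K+1}\ge y$ at time $\sigma$, then $X_\sigma\ge\frac12$. Optional stopping gives
$$\limsup_{J\to\infty}\Prob(\sigma\le T)\le\Prob\bigl(\min_{[0,T]}\La_{K+1}<y\bigr)+2\E X_0+C_\eta T(y^{-1/2}+h).$$
Let $n$, $K$ and $y$ tend to infinity, in this order. The first term vanishes by (F1) and \eqref{LZ0}, and the second by tightness of the $\La_i(0)$.
\end{proof}

By the two lemmas and (F3), each row of $U^K_{s,t}[\La]$, for the limiting ensemble $\La$, is a Cauchy sequence in $L^1(\Prob;\ell^1)$. Its limit defines the stochastic matrix $U_{s,t}$.

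\begin{lemma}\label{L:markov}
The limiting ensemble $\La$ is a Markov process.
\end{lemma}

\begin{proof}
If two solutions $\La,\tilde\La$ of \eqref{dL} have the same noise, their difference $u$ satisfies
$$\dot u_i=\sum_{j\ne i}\frac{u_j-u_i}{(\La_i-\La_j)(\tilde\La_i-\tilde\La_j)}-\frac h2u_i .$$
So $\sum(u_i)_+^2$ does not increase, and \eqref{dL} preserves the coordinatewise order. Let $f$ be a bounded increasing Lipschitz function of finitely many coordinates, and let $t>0$. Then $F_n(x)=\E[f(\La^n(t))\mid\La^n(0)=x]$ is increasing.

Let $\mathcal C_k$ be a finite partition of the space of $(\La_1(0),\dots,\La_k(0))$, consisting of cubes of side $1/k$ which cover $[-k,k]^k$ and of one remaining cell. Choose the boundaries to be null for the limiting law. We claim that
\begin{equation}\label{local}
\ep_k:=\limsup_{n\to\infty}\E\bigl|F_n-\E[F_n\mid\mathcal C_k]\bigr|\longrightarrow0\qquad(k\to\infty).
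\end{equation}

Let $X,\tilde X\in\R^n$ be equilibrium samples which lie in the same cell and are independent given that cell. The expectation in \eqref{local} is at most $2\E(F_n(\tilde X)-F_n(X))_+$. Fix $\ep>0$ and put $a=1+Bh^2$. For $B$ and $k$ large, and then $n$ large,
\begin{equation}\label{dom}
\max(X_j,\tilde X_j)\le aX_j+\ep\quad\text{for all }j
\end{equation}
with probability at least $1-\ep$. Indeed, \eqref{rig} takes care of $K<j<n-K$ for some $K=K(\ep)$, and the common cell takes care of $j\le K$. For $j\ge n-K$, both $X_j-4h^{-2}$ and $\tilde X_j-4h^{-2}$ are tight, while $(a-1)X_j\to4B$.

The process $e^{ht/2}(\La-2h^{-2})$, in the time $(e^{ht}-1)/h$, is Dyson's motion without confinement. That motion is covariant under translations and under Brownian scaling. So the solution started from $aX+\ep$ has at time $t$ the law of
$$2h^{-2}+ae^{h(t'-t)/2}\bigl(\La(t')-2h^{-2}\bigr)+(2B+\ep)e^{-ht/2},\qquad e^{ht'}-1=\frac{e^{ht}-1}{a^2},$$
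where $\La$ is stationary. As $t'-t=O(h^2)$, this is $(1+O(h^2))\La(t')+\ep+O(h)$. Hence $\E F_n(aX+\ep)\le\E F_n(X)+C\ep+o(1)$. Together with \eqref{dom} and monotonicity, this gives $\E(F_n(\tilde X)-F_n(X))_+\le C\ep+o(1)$, which proves \eqref{local}.

Let $g$ be a continuous function of finitely many values $\La_i(u)$, $u\le0$, with $|g|\le1$. The Markov property at finite $n$ and (F3) give
$$\bigl|\E\bigl[g\cdot\bigl(f(\La(t))-\E[f(\La(t))\mid\mathcal C_k]\bigr)\bigr]\bigr|\le\ep_k .$$
So the conditional expectation of $f(\La(t))$ given the past is an $L^1$ limit of functions of $\La(0)$. Such $f$ determine probability laws, and the lemma follows.
\end{proof}

\begin{proposition}\label{P:spec}
The weights $w_i(t)$, for finitely many $i$ and $t$, converge in law jointly with the paths $\La^n$. The limit $(\La,w)$ is a stationary, reversible Markov process. Given $\La$, it has the Gamma marginals of Theorem \ref{Th:main} and satisfies \eqref{dual}.
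\end{proposition}

\begin{proof}
Realize (F3) almost surely. By Lemmas \ref{L:coll} and \ref{L:esc}, each row of $U^n_{s,t}[\La^n]$ converges in $\ell^1$, in probability, to the row of $U_{s,t}$.

A conditional moment $\E[\prod_lD(\eta^l,w(t_l))\mid\La^n]$ is computed by applying in turn \eqref{dual} and the rule $D(\eta,w)D(\eta',w)=c(\eta,\eta')D(\eta+\eta',w)$. The factor $c$ is bounded in terms of the number of particles. The last step is $\E D(\eta,w)=(\theta n)^k/(\theta n)_k\to1$, where $k=\sum\eta_i$. So all conditional moments converge in probability. The limiting one-time marginals are independent Gamma laws. They have exponential moments, so the joint moments determine the joint laws, and polynomials are dense in $L^2$. This proves the convergence and \eqref{dual}. Stationarity and reversibility pass to the limit.

The conditional law of $(w(u))_{u\le s}$ depends only on $(\La(u))_{u\le s}$, and $U_{s,t}$ depends only on the path over $[s,t]$. By \eqref{dual} and Lemma \ref{L:markov}, the conditional expectation of $f(\La(t))D(\eta,w(t))$ given the past of $(\La,w)$ at time $s$ is therefore
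$$\sum_{\eta'}\E\bigl[f(\La(t))\,U_{s,t}(\eta,\eta')\bigm|\La(s)\bigr]D(\eta',w(s))$$
for every bounded $f$. Such products are total in $L^2$, so $(\La,w)$ is Markov.
\end{proof}

\section{Stochastic equations for the operator}\label{sec:sde}

Fix $n$, and let $f,g$ be polynomials or functions $f_z$. Then $\rho_n(f)$ has a continuous version, and
\begin{equation}\label{mart}
d\rho_n(f)=\rho_n(\GG f)\,dt+dM^f,\qquad d\langle M^f,M^g\rangle=\frac2\beta\langle f,g\rangle_{\rho_n}dt .
\end{equation}
Without collisions this is It\^o's formula together with \eqref{G1}. With the cutoff $J$, the drift has an error bounded by $n$ times \eqref{err}, and the quadratic variation rates increase to the stated ones, which have all moments. The estimate \eqref{LZ} below gives tightness as $J\to\infty$, and \eqref{mart} follows in the limit.

Let $F$ be a smooth real function of finitely many $\rho_n(f)$. Write $\mathcal AF$ for its drift and $\Gamma(F)$ for its quadratic variation rate. Both are functions of the state. Let $M$ and $\hat M$ be the martingale increments of $F$ over $[s,t]$, for the process and for its reversal. Then
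\begin{equation}\label{LZ1}
F_t-F_s=\tfrac12(M-\hat M),\qquad \int_s^t\mathcal AF\,du=-\tfrac12(M+\hat M).
\end{equation}
The Burkholder--Davis--Gundy inequality and stationarity give, for $p\ge2$,
\begin{equation}\label{LZ}
\Bigl\|\sup_{u\in[s,t]}|F_u-F_s|\Bigr\|_p\le C|t-s|^{1/2}\bigl\|\Gamma(F)^{1/2}\bigr\|_p .
\end{equation}
This argument applies equally to the process with a cutoff.

\begin{proof}[Proof of Theorem \ref{Th:main}]
Let $kh\le L$. By \eqref{var}, \eqref{mart} and Proposition \ref{P:energy}, $\Gamma(A_k)$ and $\Gamma(R_k)$ are bounded in every $L^p$. The Hankel determinant $\Delta=\det(\rho_n(x^{i+j}))_{i,j=0}^k$ is a constant times $\exp(-h\sum_{j\le k}R_j)$. Apply \eqref{LZ} to $\log(\ep+\Delta)$ and let $\ep\to0$. It follows that $\Delta$ never vanishes. So $A_k$ and $R_k$ are continuous semimartingales, and \eqref{LZ} gives
$$\|A_k(t)-A_k(s)\|_p+\|R_k(t)-R_k(s)\|_p\le C|t-s|^{1/2}.$$

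At a fixed time, $A$ and $R$ are sums of independent variables and obey the same bound in $x$. By Donsker's theorem they converge to independent Brownian motions of variance $2x/\beta$, with means $0$ and $x^2/2$. Kolmogorov's criterion shows that the fields $A$ and $R$ are tight. Every limit of $Y_n$ has the form $x^2/2+\frac2{\sqrt\beta}b_t(x)$, with the marginals and the regularity stated in (i).

Fix finitely many times. Along a subsequence, realize the convergence of $A$, $R$, $\La^n$ and of the weights at these times almost surely. At each of these times, $\rho_n$ converges vaguely to $\sum w_i\delta_{\La_i}$, since $\La_i\to\infty$. By (F1) and Lemma \ref{L:det}, it also converges to the spectral measure of $\HH(b_t)$. The two measures therefore agree. As the $w_i$ are positive and the $\La_i$ distinct, this proves (ii).

By (F2), the measurable map $b\mapsto\rho$ is injective on a Borel set of full Wiener measure. By the Lusin--Souslin theorem it has a measurable inverse. So $b_t$ and $(\La(t),w(t))$ are fixed measurable functions of each other. Proposition \ref{P:spec} now identifies the limit uniquely, and gives (iii) and the rest of (i).
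\end{proof}

From now on we realize all the processes on one space, so that $A$, $R$ and $\La^n$ converge almost surely. Lemma \ref{L:det} then applies almost surely at each fixed time.

\begin{proof}[Proof of Theorem \ref{Th:sde}(i)]
By \eqref{G2} and \eqref{mart}, the drift of $m_n(z)$ is
\begin{equation}\label{drift}
S_nm_n'+\Bigl(\frac1\beta-\frac12\Bigr)m_n''+\frac12+\frac h2m_n ,
\end{equation}
and the covariation rate is $\frac2\beta\langle f_z,f_\zeta\rangle_{\rho_n}=\frac2\beta m_n[z,\zeta]^2$. By \eqref{Sn} and \eqref{mass}, $S_n$, $m_n'$, $m_n''$ and $m_n[z,\zeta]$ are bounded in every $L^p$. Also
$$m_n-S_n=\sum(w_i-1)f_z(\La_i)-hz/2$$
is bounded in $L^2$, because the covariance matrix of $w$ is at most $\theta^{-1}I$. So \eqref{drift} is bounded in $L^2$.

All these quantities converge in probability at each time. Hence the drift, the covariation and their time integrals converge in $L^1$. The martingales are tight in the space of continuous paths and bounded in every $L^p$. The martingale property and the covariation therefore pass to the limit.
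\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:sde}(ii)]
Let $F_n=A_k+R_k$ with $k=\lfloor x/h\rfloor$, and let $M^n$ be its martingale part. By \eqref{var}, $\delta F_n=\delta\rho_n(g_n)$, with $g_n$ as in Lemma \ref{L:det}. Put $g=-2\varphi_x^2$. We must show that the drift of $F_n$ does not contribute to the quadratic variation of the limit.

\emph{Step 1: convergence of the rates.} Call a finite sum $\Phi=\sum\chi_l\phi_l$ \emph{simple} if each $\phi_l$ is the real or imaginary part of some $f_z$, and each $\chi_l$ is a bounded continuous function of the integrated potential on a bounded interval. Lemma \ref{L:det} gives the limit of $g_n$ near the two edges. Proposition \ref{P:energy} and \eqref{mass} control the rest of the double integral. So, at each time and in every $L^p$,
\begin{equation}\label{ratesconv}
|g_n-\Phi(Y_n)|_{\rho_n}\longrightarrow|g-\Phi(Y)|_\rho .
\end{equation}
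In the same way, the covariation rate of the martingales belonging to $x$ and $y$ converges to $\frac8\beta\langle\varphi_x^2,\varphi_y^2\rangle_\rho$.

\emph{Step 2: $\E|g-\Phi|_\rho^2$ can be made arbitrarily small.} Let $\chi\in C_c^\infty$ equal $1$ near $0$, and put $\chi_E=\chi(\cdot/E)$. Then
$$(g-g\chi_E)[\lambda,\mu]=(1-\chi_E(\mu))\,g[\lambda,\mu]-g(\lambda)\chi_E[\lambda,\mu],\qquad |\chi_E[\lambda,\mu]|\le\frac C{E+|\mu|}.$$
The numbers $|g|_\rho$, $\rho(g^2)$ and $\rho(|f_{\ii}|^2)$ are almost surely finite. So $|g-g\chi_E|_\rho\to0$ by dominated convergence. Next, $|f_z|_\rho=O(|\Im z|^{-2})$ for bounded $z$. The Helffer--Sj\"ostrand formula therefore writes $g\chi_E$ as an integral of the $f_z$ which converges in $|\cdot|_\rho$.

Thus $g$ lies almost surely in the closure of a fixed countable set of linear combinations of $\Re f_z$ and $\Im f_z$. Take the first one within $\ep$ of $g$, and replace it by $0$ if its index is too large. This gives a finite sum with bounded measurable coefficients. Approximating these in $L^4$ by bounded continuous functions gives a simple $\Phi$.

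\emph{Step 3: the drift is negligible.} Fix $\ep>0$ and consider $[0,\tau]$. By Steps 1 and 2 there is a simple $\Phi$ such that, for large $n$,
$$\Bigl\|M^n_\tau-\sum_l\int_0^\tau\chi_l\,dM^{\phi_l}\Bigr\|_2\le\ep\sqrt\tau ,$$
and the same holds for the reversed process. By tightness of $Y_n$, $\|\chi_l(u)-\chi_l(0)\|_4\to0$ as $u\to0$, uniformly in large $n$. Freeze $\chi_l$ at time $0$ in the forward integral and at time $\tau$ in the backward one, and then replace $\chi_l(\tau)$ by $\chi_l(0)$. This costs $o(\sqrt\tau)$ in $L^2$. What remains of $M^n+\hat M^n$ is $\sum\chi_l(0)(M^{\phi_l}+\hat M^{\phi_l})$, which is $O(\tau)$ by \eqref{LZ1} and the bound on \eqref{drift}. Using \eqref{LZ1} again,
$$\|F_n(\tau)-F_n(0)-M^n_\tau\|_2\le2\ep\sqrt\tau\qquad\text{for }\tau\le\tau_0(\ep),\ n\ge n_0(\ep).$$

Now take a partition of mesh $\tau\le\tau_0$, and form the sum of products of increments of $Y_n$ at the two points. Replacing the increments by martingale increments costs $O(\ep)$ in $L^1$. The new sum differs from the covariation at time $T$ by $O(\sqrt\tau)$ in $L^2$, since the differences over distinct intervals are orthogonal. Let $n\to\infty$, then $\tau\to0$, then $\ep\to0$. The covariation of $Y$ has rate $\frac8\beta\langle\varphi_x^2,\varphi_y^2\rangle_\rho$, and multiplication by $\beta/4$ gives \eqref{qv}.
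\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
By the rank one perturbation formula, the perturbed eigenvalues solve $m_n(z)=\xi$. The eigenvalues for the condition $u'(0)=\xi u(0)$ solve $m(z)=\xi$. The poles converge and $\rho_n(|f_{\ii}|^2)$ is bounded, so by Vitali's theorem $m_n\to m$ locally uniformly away from the $\La_i$. The function $m$ increases from $-\infty$ to $+\infty$ between consecutive poles. It does so on $(-\infty,\La_1)$ as well, because $\La_i\asymp i^{2/3}$ gives $\sum w_i/(1+|\La_i|)=\infty$. So each solution converges.
\end{proof}

\section{Gaussian potentials}

\begin{proof}[Proof of Theorem \ref{Th:Gauss}]
We first check that the limiting eigenvalues have quadratic covariations $\frac2\beta\delta_{ij}t$. Let $a_i$ be the drift in \eqref{dL}. For $j>i$ we have $(\La_j-\La_i)^{-1}\ge\Re(\La_j-\La_i-\ii)^{-1}$, so
$$a_1+\dots+a_k=\sum_{i\le k}\Bigl(v(\La_i)-\sum_{j>k}\frac1{\La_j-\La_i}\Bigr)\le k^2+\sum_{i\le k}|S_n(\La_i+\ii)| .$$
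The left side has mean zero by stationarity. The right side is bounded in $L^1$, by \eqref{Sn}, Lemma \ref{L:count} and the exponential tails of $\La_i$. Hence $\E|a_i|\le C_i$, uniformly in $n$. In the limit, $\La_i-\sqrt{2/\beta}\,W_i$ has locally finite variation, which proves the claim. Also $\E(\La_i(t)-\La_i(0))^2=O(t)$ by \eqref{LZ0}.

Suppose that the two lowest eigenvalues of $\HH(\tilde b_t)$ have the same finite-dimensional laws. The Dirichlet form of \eqref{OU} is the closure of $\E\|\nabla F\|^2$ on polynomials in the Wiener integrals $\int e\,d\tilde b$, $e\in\dom Q$. Here $\nabla$ is $Q^{1/2}$ times the Malliavin derivative, and $\|\cdot\|$ is the norm of $L^2(\R_+)$. The domain consists of the $F\in L^2$ with $\E(F(\tilde b_t)-F(\tilde b_0))^2=O(t)$, so it contains $\La_1$ and $\La_2$. Two facts extend from polynomials to the domain by approximation:
\begin{itemize}
\item $F(\tilde b_t)$ has quadratic variation $2\int\|\nabla F\|^2dt$;
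\item for $e\in\dom Q^{1/2}$, the weak derivative of $F$ along almost every line in the direction $\int_0^\cdot Q^{1/2}e$ is $(\nabla F,e)$.
\end{itemize}

By (F1), a real potential $f\in L^2(\R_+)$ is infinitesimally form bounded with respect to $\HH(\tilde b)$. The eigenvalues are simple. So the $i$th eigenvalue of $\HH(\tilde b)+f$ is analytic in $f$ with gradient $\psi_i^2$, and $\psi_i^2$ depends continuously on $f$ in $L^1\cap L^2$. Comparing the two derivatives on a countable core of $Q^{1/2}$, we find $\psi_i^2\in\dom Q^{1/2}$ and $\nabla\La_i=\frac2{\sqrt\beta}Q^{1/2}\psi_i^2$. Comparing the covariations then gives, almost surely,
\begin{equation}\label{orth}
\bigl(Q^{1/2}\psi_i^2,\,Q^{1/2}\psi_j^2\bigr)=\tfrac14\delta_{ij},\qquad i,j\in\{1,2\}.
\end{equation}
By the Cameron--Martin theorem we can fix a path $\tilde b$ such that \eqref{orth} holds for $\HH(\tilde b)+f$, for all $f$ in a countable dense subset of $L^2$ which contains $0$.

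Let $\mathcal P$ be the set of probability densities in $L^1\cap L^2$. For $\chi\in C_c^\infty(0,\infty)$, the function $\psi_1e^\chi$ is a positive eigenfunction of $\HH(\tilde b)+f$, where
$$f=\chi''+\chi'^2+2\chi'\psi_1'/\psi_1\in L^2 .$$
It is therefore the ground state. The normalized squares of these functions are dense in $\mathcal P$. Hence $\|Q^{1/2}g\|=\frac12$ for all $g$ in a dense subset of $\mathcal P$.

Since $Q^{1/2}$ is closed, it follows that $\mathcal P\subset\dom Q^{1/2}$ and $\|Q^{1/2}g\|\le\frac12$ on $\mathcal P$. So $\|Q^{1/2}g\|\le\frac12\int|g|$ for all real $g\in L^1\cap L^2$. By this continuity, $\|Q^{1/2}g\|=\frac12$ on all of $\mathcal P$. But for $g=(\psi_1^2+\psi_2^2)/2\in\mathcal P$, formula \eqref{orth} gives $\|Q^{1/2}g\|^2=\frac18$. This contradiction proves the first assertion.

Finally, suppose that the process $b$ of Theorem \ref{Th:main} were Gaussian. It is stationary, continuous, reversible and Markov, so its correlation operators would form a strongly continuous semigroup of self-adjoint contractions on $L^2(\R_+)$. It would then be of the form \eqref{OU}, which we have just excluded.
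\end{proof}

\end{document}
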